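\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LS}{\mathsf{LS}}
\newcommand{\LSCP}{\mathsf{LS}_{+}{+}\mathsf{CP}}
\newcommand{\cb}{\mathsf{cb}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}

\title{Blocky Covers and Exponential Lower Bounds for\\ Dag-Like Lov\'asz--Schrijver Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz--Schrijver proof systems $\LS$ and $\LS_+$ derive linear inequalities by linear and semidefinite lift-and-project. Strong lower bounds are known for their rank and for their tree-like size. Proving a superpolynomial lower bound for general, dag-like, proofs has been an open problem since the 1990s.

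We solve this problem. We give explicit 3-CNF formulas on $N$ variables whose $\LS_+$ refutations need $2^{N^{\Omega(1)}}$ lines, even when arbitrary real coefficients and cutting planes steps are allowed. For random and for explicit formulas of logarithmic width we obtain the optimal bound $2^{\Omega(N)}$, which extends to iterated Sherali--Adams and Lasserre cuts of any constant degree. The proofs split each inequality into blocks, discard the small blocks by passing to a submatrix, and show that the few blocks that remain do not suffice.
\end{abstract}

\section{Introduction}

A standard way to show that a system of linear inequalities has no Boolean solution is to keep adding valid inequalities, called cuts, until a contradiction appears. A lower bound on the number of cuts limits every solver that uses the given type of cut, however it searches for them. For Gomory--Chv\'atal cuts, Pudl\'ak \cite{Pud97} proved an exponential bound in 1997.

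In this paper we prove such a bound for the matrix cuts of Lov\'asz and Schrijver \cite{LS91}. A \emph{line} is a real affine function $\ell$ of the variables $v_1,\dots,v_N$, read as the inequality $\ell\ge0$. The \emph{axioms} of a CNF formula are the lines $v_i$ and $1-v_i$, and the line $\sum_{\lambda\in C}\lambda-1$ for every clause $C$. Here the literal $\neg v_i$ stands for $1-v_i$.

\begin{definition}[Steps and refutations]
A line $\ell$ follows from earlier lines by an \textbf{$\LS_+$ step} if
\begin{equation}\label{eq:ls}
\ell=\sum_{i=1}^N\Big(v_i\,\ell_i^{1}+(1-v_i)\,\ell_i^{0}+\gamma_i(v_i^2-v_i)\Big)+\sum_j h_j^2,
\end{equation}
where $\ell_i^0,\ell_i^1$ are nonnegative combinations of earlier lines, the $\gamma_i$ are real, and the $h_j$ are affine. An $\LS$ step is one without the squares $h_j^2$.

A line follows by a \textbf{semantic step of fan-in $d$} if some set of at most $d$ earlier lines implies it on $\{0,1\}^N$.

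A \textbf{refutation} is a sequence of axioms and derived lines that ends with $-1$. Its \emph{length} is the number of lines. The system $\LSCP$ allows both $\LS_+$ steps and semantic steps of fan-in $2$.
\end{definition}

A line may be used any number of times, so these proofs are dag-like. Some presentations also count the intermediate quadratic inequalities and the bits of the coefficients. This only makes proofs longer, so our bounds apply to those presentations too. The system $\LSCP$ contains $\LS$, $\LS_+$ and cutting planes.

Our approach resembles the work of Hambardzumyan, Myasnikov, Riazanov, Shirley and Shraibman \cite{HMRSS26} on spiky rank. They replace a ReLU gate by a few block-diagonal matrices. To prove lower bounds for thin matrices, they pass to a submatrix that misses all the small blocks, and they use linear algebra against the large blocks, of which there are few. We treat each line of a proof in a similar way. The simplest form of our argument uses the following measure.

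\begin{definition}[Certified blocky cover]\label{def:cb}
Split the variables into two parts, and index rows and columns by the assignments to these parts. A Boolean matrix is \textbf{blocky} \cite{HHH23} if its $1$-entries form rectangles, called blocks, no two of which share a row or a column. It is \textbf{certified} by a set of clauses $\cC$ if, for each block, some clause of $\cC$ is false on the whole block.

For a Boolean matrix $T$, let $\cb(T)$ be the least number of certified blocky matrices whose union contains all the $1$-entries of $T$.
\end{definition}

\subsection{Motivation and Earlier Work}

\paragraph{Lift-and-project.} The Lov\'asz--Schrijver operators are among the basic tools for strengthening linear and semidefinite relaxations. As a proof system, $\LS$ can count: it has short refutations of the pigeonhole principle \cite{Pud99}. The question of lower bounds on its length goes back to Pudl\'ak \cite{Pud99} and to Grigoriev, Hirsch and Pasechnik \cite{GHP02}. The known results are of the following kinds.
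\begin{itemize}[itemsep=0pt]
\item \emph{Rank} lower bounds hold for Tseitin formulas and for random formulas \cite{BGHMP06}.
\item \emph{Static and tree-like} proofs require exponential size \cite{GHP02,KI06,PS12}. Tree-like bounds are also known for stronger semantic systems \cite{BPS07,GP18,dREGR26}.
\item \emph{Dag-like} proofs require exponential size if one uses the weaker operator $N_0$, as shown by Dash \cite{Das05}.
\item \emph{Feasible interpolation} gives conditional lower bounds for $\LS$ \cite{Pud99}. Oliveira and Pudl\'ak \cite{OP19} introduced monotone linear programming circuits as a route to unconditional ones.
\end{itemize}
To our knowledge, no unconditional superpolynomial lower bound was known for dag-like $\LS$ refutations of any family of CNF formulas.

\paragraph{Why blocks help.} The obstacle for interpolation is that a single $\LS$ step solves a linear program. We do not analyze this program. We use only the fact that a point violating the conclusion of \eqref{eq:ls} violates one of the $2N$ lines $\ell_i^0,\ell_i^1$. One step therefore multiplies $\cb$ by at most $2N$. For suitable formulas this loss can be undone after every step, by deleting an exponentially small fraction of the rows and columns.

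\subsection{Results}

We prove three groups of results.
\begin{enumerate}[itemsep=0pt]
\item Lift-and-project steps reduce to semantic steps of polynomial fan-in (Section~\ref{sec:reduction}).
\item Random formulas of logarithmic width are maximally hard for such steps (Section~\ref{sec:random}).
\item Explicit formulas are hard as well, and for $\LSCP$ width three suffices (Section~\ref{sec:explicit}).
\end{enumerate}

\subsubsection{Application to Lift-and-Project Proofs}

Call $\ell$ a \emph{cut of degree $t$} if on $\{0,1\}^N$ it is a sum of terms $\sigma\cdot\ell_1\cdots\ell_s$. Here the $\ell_i$ are earlier lines, $\sigma$ is a polynomial that is nonnegative on $\{0,1\}^N$, and $\deg\sigma+s\le t$. This covers every inequality obtained by applying a constant level of the Sherali--Adams or Lasserre hierarchy to all the lines derived so far.

\begin{proposition}\label{prop:fanin}
An $\LSCP$ refutation of length $S$ yields a semantic refutation of fan-in $2N$ and length at most $4NS^2$. Every cut of degree $t$ is a semantic step of fan-in $t(N+1)^t$.
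\end{proposition}

A formula with $d$ clauses is refuted by a single semantic step of fan-in $d$. Our formulas will thus have polynomially many more clauses than variables.

\subsubsection{Bounds for Random Formulas}

A \emph{random $k$-CNF} consists of $2^kN$ independent clauses, each chosen uniformly among the clauses on $k$ distinct variables.

\begin{theorem}\label{thm:random}
There is a constant $\delta>0$ such that the following holds. Let $N$ be even, $d\ge2$, and $40\log(dN^2)\le k\le\delta N/2$. With probability $1-o(1)$, a random $k$-CNF is unsatisfiable and all its semantic refutations of fan-in $d$ have length $2^{\Omega(N)}$.
\end{theorem}

By Proposition~\ref{prop:fanin}, a random $\lceil130\log N\rceil$-CNF requires $\LSCP$ refutations of length $2^{\Omega(N)}$ with high probability. This formula has polynomial size. The bound is tight up to the constant in the exponent, since resolution refutes every unsatisfiable formula in length $2^{O(N)}$.

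\subsubsection{Bounds for Specific Formulas}

Our explicit formulas are Tseitin formulas on expanders in which the value of every edge is shared among three parties. The main result is the following.

\begin{theorem}\label{thm:3cnf}
There is an explicit family of unsatisfiable 3-CNF formulas on $N$ variables all of whose $\LSCP$ refutations have length $2^{N^{\Omega(1)}}$.
\end{theorem}

A wider encoding of the same formulas matches the bound for random formulas.

\begin{theorem}\label{thm:wide}
For every constant $c\ge1$ there is an explicit family of unsatisfiable CNF formulas with $N$ variables, width $O(\log N)$ and $N^{O(1)}$ clauses, all of whose semantic refutations of fan-in $N^c$ have length $2^{\Omega(N)}$.
\end{theorem}

Taking $c=t+1$ gives the same bound for refutations by cuts of degree $t$.

Our method has two limits. It needs formulas with many clauses, and it needs the lines that are kept for later use to be linear. We leave both of the following questions open.

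\begin{problem}
Do random 3-CNF formulas with $O(N)$ clauses require $\LS$ refutations of superpolynomial length?
\end{problem}

\begin{problem}
Prove a superpolynomial lower bound for the dag-like system $\LS^3$ of \cite{GHP02}, in which derived quadratic inequalities may also be multiplied by literals.
\end{problem}

\subsubsection{Relations to Other Techniques}

The tools that we use have the following origins.

\paragraph{Bottleneck counting.} The tree in Lemma~\ref{lem:shrink} is a form of the argument of Haken and Cook \cite{HC99}, as developed by Jukna \cite{Juk99}, who allows gates of growing fan-in, and by Sokolov \cite{Sok24}. Lower bounds for semantic cutting planes are due to Filmus, Hrube\v{s} and Pudl\'ak \cite{FHL16}. Random formulas of logarithmic width were shown to be hard for cutting planes in \cite{HP17,FPPR22}, and we treat unbalanced clauses in the same spirit. What Section~\ref{sec:random} adds is that this argument survives a fan-in larger than the number of variables, where Proposition~\ref{prop:fanin} applies.

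\paragraph{Lifting.} Section~\ref{sec:explicit} deletes error sets in the order of the proof, as Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS20} do. Dense sets and their use with Hadamard gadgets come from \cite{GLMWZ16,KMR17}. The signed weight in Lemma~\ref{lem:large} is Grigoriev's functional for Tseitin formulas \cite{Gri01}. The new ingredients are the selectors of Lemma~\ref{lem:group}, the third party that absorbs them, and the joint decomposition in Lemma~\ref{lem:small}.

\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:reduction} proves Proposition~\ref{prop:fanin}. Section~\ref{sec:random} treats random formulas and Section~\ref{sec:explicit} treats explicit ones. The last two sections can be read independently of each other.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $\mu$ for the uniform probability measure on a finite ambient set. When we pass to a subset, $\mu$ still refers to the original set.

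A point \emph{violates} a line $\ell$ if $\ell$ is negative there. A \emph{threshold matrix} is a Boolean matrix in which $T(x,y)=1$ exactly when $a_1(x)+a_2(y)<0$, for some real functions $a_1,a_2$. Under any split of the variables, the points that violate a line form a threshold matrix. Every submatrix of a threshold matrix is a threshold matrix.

\begin{fact}\label{fact:corner}
If at least an $\varepsilon$ fraction of the entries of a threshold matrix are $1$, then it has an all-ones submatrix with at least an $\varepsilon/2$ fraction of the rows and at least an $\varepsilon/2$ fraction of the columns.
\end{fact}
\begin{proof}
At least an $\varepsilon/2$ fraction of the rows have density at least $\varepsilon/2$. Their supports are nested, so they all contain the smallest one.
\end{proof}

We use two standard results.

\begin{fact}[Carath\'eodory]\label{fact:cara}
A nonnegative combination of vectors in a real space of dimension $D$ is a nonnegative combination of at most $D$ of them.
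\end{fact}

\begin{fact}[Hoeffding \cite{Hoe63}]\label{fact:hoeffding}
A uniformly random $k$-subset of a set contains at most $(1/2-\varepsilon)k$ elements of a fixed half of that set with probability at most $e^{-2\varepsilon^2k}$.
\end{fact}

\section{Connection to lift-and-project proofs}\label{sec:reduction}

We prove a refinement of Proposition~\ref{prop:fanin} in which the variables come in groups. At any given point only one premise per group is relevant, and the values of that group determine which one.

\begin{lemma}\label{lem:group}
Partition the variables into groups $V_1,\dots,V_q$. Let $\Omega\subseteq\{0,1\}^N$ be a set whose points have at most $M$ different restrictions to each group. An $\LSCP$ refutation of length $S$ can be extended to a sequence of at most $2qMS^2$ lines, ending with $-1$, in which every line $\ell$ satisfies one of the following:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
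\item $\ell$ is an axiom;
\item $\ell$ follows by a semantic step of fan-in $2$;
\item there are earlier lines $L_{j,\beta}$, one for each group $V_j$ and each restriction $\beta$ to it, such that every $\xi\in\Omega$ that violates $\ell$ violates $L_{j,\xi|V_j}$ for some $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\ell$ is derived by \eqref{eq:ls}, and put
\[
L_{j,\beta}=\sum_{i\,:\,v_i\in V_j}\ell_i^{\beta_i}.
\]
At a Boolean point $\xi$ the terms $v_i^2-v_i$ vanish and the squares are nonnegative. Hence
\[
\ell(\xi)\ \ge\ \sum_{i}\ell_i^{\xi_i}(\xi)\ =\ \sum_j L_{j,\xi|V_j}(\xi),
\]
which gives (iii).

Each $L_{j,\beta}$ is a nonnegative combination of fewer than $S$ earlier lines. Insert its partial sums before $\ell$, starting with the line $0$. Each of them satisfies (ii). This adds at most $qMS$ lines for every line of the refutation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fanin}]
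For the first claim, apply Lemma~\ref{lem:group} with $\Omega=\{0,1\}^N$ and groups of size one. Then $q=N$ and $M=2$, and a line of type (iii) follows from $2N$ earlier lines.

For the second claim, the terms of a cut of degree $t$ lie in a space of dimension at most $(N+1)^t$. By Fact~\ref{fact:cara}, the cut is a nonnegative combination of at most that many terms. These terms involve at most $t(N+1)^t$ lines, and they are nonnegative at every Boolean point that satisfies those lines.
\end{proof}

\section{Non-explicit lower bounds}\label{sec:random}

\subsection{Lower bound framework}

Split the variables of a CNF formula into two parts, and let $X$ and $Y$ be the sets of assignments to them. Clause number $i$ is false exactly on a rectangle $A_i\times B_i$, where $A_i$ and $B_i$ consist of the assignments that falsify its literals in the respective part.

\begin{theorem}\label{thm:frameA}
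Let $\cC$ be a set of clauses of the formula, let $d,w$ be positive integers, and let $K\ge(5dw^2)^2$. Assume the following.
\begin{enumerate}[label=(P\arabic*),itemsep=0pt]
\item There are $X_0\subseteq X$ and $Y_0\subseteq Y$, each of measure at least $1/2$, such that all clauses outside $\cC$ are true on $X_0\times Y_0$.
\item For every $P\subseteq\cC$ with $|P|\in\{1,w\}$, the sets $\bigcap_{i\in P}A_i$ and $\bigcap_{i\in P}B_i$ have measure at most $K^{-|P|}$.
\end{enumerate}
Then every semantic refutation of fan-in $d$ has length greater than $K^{w/2}/4$.
\end{theorem}

Throughout this section, $\cb$ refers to $\cC$. The key point is that a large cover of a threshold matrix can be traded for a small cover of almost all of it.

\begin{lemma}\label{lem:shrink}
Assume (P2). Let $T$ be a threshold matrix on $X'\times Y'\subseteq X\times Y$ with $\cb(T)\le r$, where $r\ge w$. One can delete a set of rows and a set of columns, each of measure at most $(r/K)^w$, so that the remaining submatrix has $\cb\le w^2$.
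\end{lemma}
\begin{proof}
A \emph{labelling} of $T$ assigns a set $P_x\subseteq\cC$ to each row and a set $Q_y\subseteq\cC$ to each column, so that
\begin{itemize}[itemsep=0pt]
\item $x\in A_i$ for all $i\in P_x$, and $y\in B_i$ for all $i\in Q_y$;
\item $P_x\cap Q_y\ne\emptyset$ whenever $T(x,y)=1$.
\end{itemize}
A cover by $r$ certified blocky matrices gives a labelling with sets of size at most $r$: choose a certifying clause for each block, and give it to the rows and columns of that block. Conversely, suppose that all the sets in a labelling have size at most $w$. For $s,s'\le w$, consider the matrix with a $1$ wherever the $s$-th element of $P_x$ exists and equals the $s'$-th element of $Q_y$. These $w^2$ matrices are blocky and certified, and they cover $T$. So it suffices to shrink the labels.

We start with the rows. Build a tree whose nodes are subsets of $\cC$, with root $\emptyset$. A node $P$ is not expanded if $|P|=w$ or if $P$ meets every $Q_y$. Otherwise, among the columns with $Q_y\cap P=\emptyset$, let $y_P$ be one that minimizes $a_2(y)$. The children of $P$ are the sets $P\cup\{i\}$ with $i\in Q_{y_P}$.

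The tree has at most $r^w$ nodes of size $w$. For each such node $P$, delete the rows in $\bigcap_{i\in P}A_i$. By (P2), the deleted rows have measure at most $(r/K)^w$.

Let $x$ be a surviving row, and let $P$ be a deepest node such that $x\in A_i$ for all $i\in P$. Then $|P|<w$. We claim that $P$ can replace $P_x$. Suppose instead that $T(x,y)=1$ and $Q_y\cap P=\emptyset$. Then $y_P$ is defined and $a_2(y_P)\le a_2(y)$, so $T(x,y_P)=1$. Hence some $i$ lies in $P_x\cap Q_{y_P}$. As $x\in A_i$, the child $P\cup\{i\}$ contradicts the choice of $P$.

All row labels now have size at most $w\le r$. The same argument with rows and columns exchanged shrinks the column labels and leaves the row labels unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frameA}]
Suppose there is a refutation of length $S\le K^{w/2}/4$. Let $T_j$ be the threshold matrix of the points that violate its $j$-th line. We construct nested rectangles $X_0\times Y_0\supseteq X_1\times Y_1\supseteq\cdots$ such that $T_j$ has $\cb\le w^2$ on $X_j\times Y_j$.

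If line $j$ is an axiom, then by (P1) the matrix $T_j$ has $\cb\le1$ on $X_{j-1}\times Y_{j-1}$, and we delete nothing. Otherwise, $T_j$ is covered by at most $d$ earlier matrices. Since $\cb$ does not grow on submatrices, $T_j$ has $\cb\le dw^2$ on $X_{j-1}\times Y_{j-1}$. Lemma~\ref{lem:shrink} provides $X_j\times Y_j$, and each side loses measure at most $(dw^2/K)^w\le K^{-w/2}$.

At the end, $X_S$ and $Y_S$ have measure at least $1/4$. The matrix $T_S$ is all ones, so a set of measure at least $1/16$ is covered by $w^2$ certified blocky matrices. Each row of such a matrix is supported inside a single $B_i$, so its $1$-entries have measure at most $1/K$. This gives $K\le16w^2$, a contradiction.
\end{proof}

\subsection{Lower bound for random formulas}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The expected number of satisfying assignments is $2^N(1-2^{-k})^{2^kN}\le(2/e)^N$, so the formula is unsatisfiable with probability $1-o(1)$.

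We apply Theorem~\ref{thm:frameA} with
\[
\delta=2^{-80},\qquad w=\lfloor\delta N/k\rfloor,\qquad K=2^{k/20}.
\]
Note that $\delta N/2\le kw\le\delta N$ and $\sqrt K\ge dN^2\ge5dw^2$. Split the variables into two equal halves. Let $\cC$ consist of the clauses that have at least $k/10$ variables in each half.

For (P1), remove $B_i$ from $Y$ whenever clause $i$ has fewer than $k/10$ variables in the first half. Such a set $B_i$ has measure at most $2^{k/10-k}$. By Fact~\ref{fact:hoeffding}, the expected measure removed is at most
\[
2^kN\cdot e^{-0.32k}\cdot2^{k/10-k}\le Ne^{-k/4}=o(1).
\]
Treat $X$ symmetrically. By Markov's inequality, (P1) holds with probability $1-o(1)$.

For (P2), the case $|P|=1$ follows from the definition of $\cC$. For the case $|P|=w$, fix $w$ clause indices and reveal their $kw$ variable occurrences one at a time. Whatever happened earlier, an occurrence repeats a previous variable with probability at most $k(w-1)/(N-k)\le\delta$. So the probability of at least $kw/20$ repeats is at most $2^{kw}\delta^{kw/20}=8^{-kw}$. There are at most $(2^kN)^w\le4^{kw}$ choices of indices. Hence, with probability at least $1-2^{-kw}$, every $w$ clauses have fewer than $kw/20$ repeats.

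In that event, any $w$ clauses of $\cC$ contain at least $kw/10-kw/20=kw/20$ distinct variables from each half. Falsifying all their literals in one half fixes these variables, and (P2) follows.

Theorem~\ref{thm:frameA} now gives length greater than $2^{kw/40}/4\ge2^{\delta N/80}/4$.
\end{proof}

\section{Explicit lower bounds}\label{sec:explicit}

\subsection{Lower bound framework}

Let $H=(V,E)$ be a $\Delta$-regular graph with $n$ edges such that
\[
|\partial U|\ge\min(|U|,|V\setminus U|)\qquad\text{for all }U\subseteq V.
\]
Here the \emph{cut} $\partial U$ is the set of edges that leave $U$. Explicit infinite families of such graphs exist for a suitable constant $\Delta\ge3$ \cite{HLW06}. We assume that $n$ is sufficiently large, and we put $w=\lfloor|V|/100\rfloor=\Omega(n)$. Fix charges $\tau\colon V\to\F_2$ whose sum is $1$.

Let $b$ be even, $\Sigma=\F_2^b$ and $m=2^b$. Define $g\colon\Sigma\to\F_2$ by $g(\alpha)=\sum_{i\le b/2}\alpha_i\alpha_{i+b/2}$. A \emph{point} is a triple $u=(u^1,u^2,u^3)$, where $u^p\in\Sigma^E$ belongs to party $p$. It gives the edge $e$ the value
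\[
z_e(u)=g(u^1_e+u^2_e+u^3_e).
\]
The point \emph{fails at} a vertex $v$ if $\sum_{e\ni v}z_e(u)\ne\tau(v)$. Summing over all vertices shows that every point fails somewhere.

A \emph{box} is a set of points of the form $X_1\times X_2\times X_3$. A \emph{threshold set} is a set of the form $\{u:a_1(u^1)+a_2(u^2)+a_3(u^3)<0\}$, for arbitrary real functions $a_p$.

\begin{theorem}\label{thm:frameB}
Let $m\ge\max(n^{100},(2d)^8)$. Let $T_1,\dots,T_S$ be threshold sets such that $T_S$ contains all points and every $T_j$ satisfies one of the following.
\begin{enumerate}[label=(D\arabic*),itemsep=0pt]
\item There is a vertex at which all points of $T_j$ fail.
\item There are at most $d$ maps from points to $\{1,\dots,j-1\}$, called \emph{selectors}, each depending on a single party. Every $u\in T_j$ lies in $T_{f(u)}$ for some selector $f$.
\end{enumerate}
Then $S\ge m^{w/48}/2$.
\end{theorem}

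The proof uses two notions. The first describes the parity constraints that follow from a few vertices. The graph $H$ is connected, so a cut $\Gamma$ determines its two sides. If $|\Gamma|<|V|/2$, then by expansion its smaller side $U_\Gamma$ has at most $|\Gamma|$ vertices. For such a cut put
\[
\chi_\Gamma(u)=(-1)^{\sum_{v\in U_\Gamma}\tau(v)+\sum_{e\in\Gamma}z_e(u)}.
\]
If $|\Gamma|+|\Gamma'|<|V|/2$, then the smaller side of the cut $\Gamma\triangle\Gamma'$ is $U_\Gamma\triangle U_{\Gamma'}$. Therefore
\begin{equation}\label{eq:mult}
\chi_{\Gamma\triangle\Gamma'}=\chi_\Gamma\,\chi_{\Gamma'}.
\end{equation}
For $I\subseteq E$ with $|I|\le w$, a point $u$ is \emph{consistent on $I$} if $\chi_\Gamma(u)=1$ for all cuts $\Gamma\subseteq I$. This depends only on the coordinates of $u$ in $I$.

The second notion is density. A nonempty set $X\subseteq\Sigma^E$ is \emph{$(I,\lambda)$-dense} if its elements all agree on $I$ and
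\[
\Pr_{x\in X}[x_J=\beta]\le(\lambda/m)^{|J|}\qquad\text{for all }J\subseteq E\setminus I\text{ and }\beta\in\Sigma^J.
\]
A box is $(I,\lambda)$-dense if its three sides are. We fix $\kappa=m^{1/8}$.

We need two lemmas, which are proved in the next two subsections. The first discards the small blocks and leaves a partition into few cells.

\begin{lemma}\label{lem:small}
Let $T$ be a threshold set and $G$ a box. By deleting measure at most $m^{-w/48}$ from each side of $G$, one can obtain a box $G'$ that is partitioned into at most $m^{4w}$ boxes, called \emph{cells}, with the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Each cell $C$ has a set $I_C\subseteq E$ with $|I_C|\le w$ on which all its points agree.
\item For every $u\in C\cap T$, the set $T\cap G$ contains an $(I_C,\kappa)$-dense box that agrees with $u$ on $I_C$.
\end{enumerate}
\end{lemma}

The second says that so few cells cannot account for a dense box, even after one party has been fixed completely. Call a box \emph{refuted} if $\chi_\Gamma=-1$ on all of it, for some cut $\Gamma$ with $|\Gamma|\le w$.

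\begin{lemma}\label{lem:large}
Let $|I|\le w$ and $W=\{x\}\times Y\times Z$, where $Y$ and $Z$ are $(I,\kappa^2)$-dense. If the points of $W$ are consistent on $I$, then $W$ has no partition into at most $m^{4w}$ refuted boxes.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:frameB}]
Let $G^0$ be the set of all points. For $j\ge1$, obtain $G^j$ by applying Lemma~\ref{lem:small} to $T_j$ and $G^{j-1}$. Call a box \emph{good} if, for some $I$ with $|I|\le w$, it is $(I,\kappa)$-dense and its points are consistent on $I$.

We claim that $T_j\cap G^{j-1}$ never contains a good box. Suppose otherwise, and take the least such $j$. Let $X_1\times X_2\times X_3$ be a good box in $T_j\cap G^{j-1}$, with associated set $I$.

First suppose that $T_j$ satisfies (D1) with vertex $v$. For any $x\in X_1$, the box $\{x\}\times X_2\times X_3$ is refuted by the cut $\partial\{v\}$, which has size $\Delta\le w$. This contradicts Lemma~\ref{lem:large}.

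Now suppose that $T_j$ satisfies (D2). For some selector $f$, we have $u\in T_{f(u)}$ for at least a $1/d$ fraction of the points of the good box. By symmetry we may assume that $f$ depends on party $1$. By averaging, there is $x\in X_1$ such that, with $i=f(x)<j$, the set $T_i$ contains at least a $1/d$ fraction of $\{x\}\times X_2\times X_3$. On this slice $T_i$ is a threshold matrix, so Fact~\ref{fact:corner} gives a sub-box
\[
W=\{x\}\times Y\times Z\subseteq T_i\qquad\text{with}\qquad |Y|\ge\frac{|X_2|}{2d},\quad |Z|\ge\frac{|X_3|}{2d}.
\]
Since $2d\le\kappa$, the sets $Y$ and $Z$ are $(I,\kappa^2)$-dense.

We have $W\subseteq G^{j-1}\subseteq G^i$, so the cells of $G^i$ partition $W$ into at most $m^{4w}$ boxes. By Lemma~\ref{lem:large}, there is a cell $C$ such that $C\cap W$ is nonempty and not refuted. For a cut $\Gamma\subseteq I_C$, the function $\chi_\Gamma$ is constant on $C$ by (a), so it equals $1$ there. Thus any $u\in C\cap W$ is consistent on $I_C$. It also lies in $T_i$, so (b) gives a good box in $T_i\cap G^{i-1}$. This contradicts the choice of $j$ and proves the claim.

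If $S<m^{w/48}/2$, then each side of $G^{S-1}$ has measure at least $1/2$, and so it is $(\emptyset,\kappa)$-dense. Then $G^{S-1}=T_S\cap G^{S-1}$ is itself a good box, contrary to the claim.
\end{proof}

\subsection{Small blocks}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Write $G=G_1\times G_2\times G_3$, and let $a_1,a_2,a_3$ define $T$. Say that $x\in G_p$ is \emph{content with} $J\subseteq E$ if the set
\[
\{x'\in G_p:\ x'_J=x_J,\ a_p(x')\le a_p(x)\}
\]
has a $(J,\kappa)$-dense subset. For each point, we look for a small $J$ with which all three parties are content.

\paragraph{Requests.} Fix $p$, $J$ and $\alpha\in\Sigma^J$. Let $B$ be the set of $x\in G_p$ with $x_J=\alpha$ that are not content with $J$. No subset of $B$ is $(J,\kappa)$-dense, because an element of that subset that maximizes $a_p$ would be content.

We exhaust $B$ greedily. As long as the remaining set is nonempty, it is not dense. So there are a nonempty $R\subseteq E\setminus J$ and a value $\beta\in\Sigma^R$ such that more than a $(\kappa/m)^{|R|}$ fraction of the remaining elements have $x_R=\beta$. Remove these elements, and say that they \emph{request} $R$ at $J$. Add $\beta$ to a list $\Lambda_p(J,\alpha,R)$, which is initially empty.

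The fractions removed in the successive rounds sum to at most $1+\frac12+\dots+\frac1{|B|}\le1+nb$. Hence, for every nonempty $R$,
\begin{equation}\label{eq:list}
\frac{|\Lambda_p(J,\alpha,R)|}{m^{|R|}}\le\frac{1+nb}{\kappa^{|R|}}\le\Big(\frac{1+nb}{\kappa}\Big)^{|R|}.
\end{equation}
Note that $1+nb\le\kappa$, since $m\ge n^{100}$ and $n$ is large.

\paragraph{The process.} Given $u\in G$, start with $J=\emptyset$. While $|J|\le w$ and some $u^p$ is not content with $J$, take the least such $p$ and add the request of $u^p$ at $J$ to $J$.

A \emph{transcript} is a sequence of pairs $(p,R)$ in which the sets $R$ are nonempty and disjoint. Its \emph{size} is the total size of these sets. Every run of the process produces a transcript. There are at most $(6n)^s$ transcripts of size $s$: list the edges in order, and record for each edge its party and whether it is the last one in its set.

\paragraph{Deletion.} Fix a party $p$. Consider every transcript of some size $s>w$ in which $p$ contributes at least $s/3$ edges. Delete from $G_p$ each $x$ that satisfies $x_R\in\Lambda_p(J,x_J,R)$ at all steps $(p,R)$ of this transcript, where $J$ is the union of the sets that precede the step.

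To bound the measure of these $x$ for one transcript, reveal the coordinates of a uniform $x\in\Sigma^E$ in the order of the transcript. The conditional probability of passing each step of $p$ is bounded by \eqref{eq:list}. The total measure deleted from $G_p$ is therefore at most
\[
\sum_{s>w}(6n)^s\Big(\frac{1+nb}{\kappa}\Big)^{s/3}\le\sum_{s>w}m^{-s/48}\le m^{-w/48}.
\]
Here we used $\kappa^{1/3}=m^{1/24}$ and $6n(1+nb)^{1/3}\le m^{1/48}$, which holds for $m\ge n^{100}$ and large $n$.

Let $G'$ be the box that remains. In any transcript, some party contributes at least a third of the edges. So no point of $G'$ produces a transcript of size more than $w$. For each $u\in G'$, the process thus ends with $|J|\le w$ and all three parties content.

\paragraph{Cells.} Put two points of $G'$ in the same cell $C$ if they produce the same transcript and agree on its final set, which we call $I_C$. Membership in a cell is a conjunction of conditions that each involve one party, so cells are boxes. Their number is at most $\sum_{s\le w}(6nm^3)^s\le m^{4w}$, and (a) holds by definition.

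For (b), let $u\in C\cap T$. Each $u^p$ is content with $I_C$. So there is an $(I_C,\kappa)$-dense set $X_p\subseteq G_p$ that agrees with $u^p$ on $I_C$ and on which $a_p\le a_p(u^p)$. On $X_1\times X_2\times X_3$, the sum $a_1+a_2+a_3$ is at most its value at $u$, which is negative. Hence this box lies in $T\cap G$.
\end{proof}

\subsection{Large blocks}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
All expectations are over a uniform point of $W$. We construct a signed weight whose mean is at least $1/2$ and to which every refuted box contributes very little.

\paragraph{A bound for one cut.} Let $C=\{x\}\times Y'\times Z'$ be a sub-box of $W$. Let $\Gamma$ be a cut with $|\Gamma|<|V|/2$, and put $J=\Gamma\setminus I$. We claim that
\begin{equation}\label{eq:disc}
\big|\E[\mathbf 1_C\,\chi_\Gamma]\big|\le m^{-|J|/4}.
\end{equation}
For $\eta\ne0$, the function $\gamma\mapsto g(\gamma+\eta)+g(\gamma)$ is affine and not constant. Hence, for each edge $e$, the $m\times m$ matrix with entries $(-1)^{g(x_e+\beta+\gamma)}$ has orthogonal rows and spectral norm $\sqrt m$. Let $D$ be the tensor product of these matrices over $e\in J$.

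Define vectors indexed by $\Sigma^J$ by
\[
\pi(\beta)=\Pr_{y\in Y}[y\in Y',\ y_J=\beta],\qquad \pi'(\gamma)=\Pr_{y\in Z}[y\in Z',\ y_J=\gamma].
\]
The values $z_e$ with $e\in I$ are constant on $W$, so $\E[\mathbf 1_C\chi_\Gamma]=\pm\,\pi^{\mathsf T}D\pi'$. The entries of $\pi$ sum to at most $1$, and each is at most $(\kappa^2/m)^{|J|}$. So $\|\pi\|_2^2\le(\kappa^2/m)^{|J|}$, and the same holds for $\pi'$. This gives the bound $m^{|J|/2}(\kappa^2/m)^{|J|}=m^{-|J|/4}$, as claimed.

\paragraph{The weight.} Let $\cL$ be the set of cuts $\Gamma$ with $|\Gamma\setminus I|\le40w$. Each of them has size at most $41w<|V|/2$. Let $h$ be the number of cuts contained in $I$, including the empty cut, and define
\[
\psi=\frac1h\sum_{\Gamma\in\cL}\chi_\Gamma.
\]
Two cuts that agree outside $I$ differ by a cut contained in $I$. So at most $hn^s$ cuts have $|\Gamma\setminus I|=s$. Put $\theta=nm^{-1/4}$, and note that $\theta\le m^{-1/5}\le1/3$.

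By consistency, $\chi_\Gamma=1$ on $W$ for the $h$ cuts contained in $I$. Applying \eqref{eq:disc} with $C=W$ to the other cuts gives
\begin{equation}\label{eq:total}
\E[\psi]\ge1-\sum_{s\ge1}\theta^s\ge\frac12.
\end{equation}

\paragraph{Refuted boxes.} Let $C\subseteq W$ be a nonempty box that is refuted by the cut $\Gamma_0$. Then $\Gamma_0\ne\emptyset$, so the map $\Gamma\mapsto\Gamma\triangle\Gamma_0$ pairs up the cuts. Since $42w<|V|/2$, equation \eqref{eq:mult} shows that two paired cuts in $\cL$ cancel on $C$. A cut $\Gamma\in\cL$ whose partner is outside $\cL$ has $|\Gamma\setminus I|>39w$. By \eqref{eq:disc},
\[
\big|\E[\mathbf 1_C\,\psi]\big|\le\sum_{s>39w}\theta^s\le\theta^{39w}\le m^{-7w}.
\]
A partition of $W$ into at most $m^{4w}$ refuted boxes would now give $\E[\psi]\le m^{-3w}$, contradicting \eqref{eq:total}.
\end{proof}

\subsection{The formulas}

For a vertex $v$ and a party $p$, the \emph{view} $(v,p)$ is the string of the $\Delta b$ bits of $u^p$ on the edges at $v$, in a fixed order. The three views at $v$ determine whether $u$ fails at $v$.

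\begin{proof}[Proof of Theorem~\ref{thm:wide}]
Let $b$ be the least even integer with $2^b\ge n^{100+16c}$. The variables are the $N=3nb$ bits of $u$. For every vertex $v$, and every triple of values of its views that fails at $v$, include the clause that forbids this triple. The formula is unsatisfiable. It has width $3\Delta b=O(\log N)$ and at most $|V|m^{3\Delta}=N^{O(1)}$ clauses.

Consider a semantic refutation of fan-in $d=N^c$. The points that violate a line form a threshold set. This set satisfies (D1) if the line is an axiom or has no premises. Otherwise it satisfies (D2), with constant selectors. For large $n$ we have $N\le n^2$, so $(2d)^8\le m$. By Theorem~\ref{thm:frameB}, the length is at least $2^{bw/48}/2=2^{\Omega(N)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3cnf}]
Let $b$ be the least even integer with $2^b\ge n^{100}$. The variables are the bits of $u$, together with a variable $t_{v,p,\sigma}$ for every view $(v,p)$ and every binary string $\sigma$ of length at most $\Delta b$. The intended meaning of $t_{v,p,\sigma}$ is that the view begins with $\sigma$. The clauses are:
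\begin{enumerate}[itemsep=0pt]
\item $t_{v,p,\sigma}$, for the empty string $\sigma$;
\item $t_{v,p,\sigma}\wedge(\text{bit }|\sigma|+1\text{ of the view }(v,p)\text{ equals }\beta)\rightarrow t_{v,p,\sigma\beta}$, for $|\sigma|<\Delta b$ and $\beta\in\{0,1\}$;
\item $\neg t_{v,1,\sigma_1}\vee\neg t_{v,2,\sigma_2}\vee\neg t_{v,3,\sigma_3}$, for every triple of strings of length $\Delta b$ that fails at $v$.
\end{enumerate}
This is a 3-CNF with $N\le3nb+6|V|m^\Delta=n^{O(1)}$ variables. The first two types of clauses force the variables of the actual views of $u$ to be true. Since $u$ fails at some vertex, a clause of the third type is then false. So the formula is unsatisfiable.

Let $\Omega$ be the set of assignments in which every variable $t_{v,p,\sigma}$ has its intended value. We identify $\Omega$ with the set of points. Form one group of variables for each view $(v,p)$, containing all the variables $t_{v,p,\sigma}$. Add each bit of $u$ to the group of one of the two views that contain it. There are $q=3|V|$ groups. On $\Omega$, each group is determined by its view, so it depends on one party and takes at most $M=m^\Delta$ values.

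Apply Lemma~\ref{lem:group} to an $\LSCP$ refutation of length $S$. On $\Omega$ every variable depends on one party, so the points that violate any line form a threshold set. We check the hypotheses of Theorem~\ref{thm:frameB} for these sets.
\begin{itemize}[itemsep=0pt]
\item A clause of the third type is violated only by points that fail at its vertex. The other axioms, and lines derived from no premises, are violated nowhere on $\Omega$. All of these satisfy (D1).
\item Any other line of type (ii) satisfies (D2), with at most two constant selectors.
\item A line of type (iii) satisfies (D2), with one selector for each group $V_j$. This selector maps $\xi\in\Omega$ to the index of the line $L_{j,\xi|V_j}$, and it depends on a single party.
\end{itemize}
We may thus take $d=3|V|\le3n$, and $(2d)^8\le m$ holds. The theorem gives
\[
6|V|m^{\Delta}S^2\ge m^{w/48}/2.
\]
Since $w=\Omega(n)$ and $\Delta$ is constant, $S\ge n^{\Omega(n)}=2^{N^{\Omega(1)}}$.
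\end{proof}

\end{document}
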